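\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\DeclareMathOperator\dist{dist}
\DeclareMathOperator\im{Im}

\title{On universality of subsequences of Fourier partial sums and a problem of Ul'yanov.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\pagestyle{plain}

\begin{abstract}
The Fourier partial sums of an integrable function always have a subsequence which converges almost everywhere. Ul'yanov asked whether the growth of its indices can be bounded independently of the function. We prove that it cannot. Given any sequence $\omega(j)$, quasi all $f\in L^1(\mathbb T)$ have the following property: for every increasing sequence $(n_j)$ with $n_j\leq\omega(j)$ for all large $j$, the values $S_{n_j}(f,t)$ are dense in $\mathbb C$ for almost every $t$.
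\end{abstract}
\maketitle

\section{Introduction and notation.}

We write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $|E|$ for the Lebesgue measure of $E\subseteq\mathbb T$, normalized so that $|\mathbb T|=1$. The norms $\|\cdot\|_p$ refer to this measure. For $f\in L^1(\mathbb T)$ we put
$$\widehat f(k)=\frac 1{2\pi}\int_{-\pi}^{\pi}f(t)e^{-ikt}\,dt,\qquad S_n(f,t)=\sum_{k=-n}^n\widehat f(k)e^{ikt}.$$
The words ``quasi all'' mean ``all elements of some dense $G_{\delta}$ set''. Sequences of indices $(n_j)$ are always strictly increasing sequences of positive integers.

Three groups of known results lead to our problem.

The first concerns universality. M\"uller \cite{M} and Herzog and Kunstmann \cite{HK} showed that, on a given countable set, the partial sums of quasi all continuous functions, and of quasi all functions in the disc algebra, have subsequences converging to any prescribed values. Papachristodoulos and Papadimitrakis \cite{PP} constructed such functions and studied how universality coexists with convergence: their series can be made to converge outside a set of Hausdorff dimension zero. For continuous functions, Carleson's theorem confines universality to a null set.

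The second concerns $L^1(\mathbb T)$, where there is no such restriction. Kolmogorov \cite{K1} found a Fourier series which diverges almost everywhere. Gosselin \cite{Go} proved that for every sequence $(n_j)$ there is an $f\in L^1(\mathbb T)$ for which $S_{n_j}(f,t)$ diverges almost everywhere. Totik \cite{T} obtained divergence everywhere, and Konyagin \cite{Ko2} did so in every Orlicz class $\Phi(L)$ with $\Phi(u)=o(u\log\log u)$. In these theorems the sequence is given first and the function is fitted to it. For recent work on the full sequence see \cite{Ga}.

The third goes in the opposite direction. By another theorem of Kolmogorov \cite{K2}, the conjugate function operator is of weak type $(1,1)$, and consequently
\begin{equation}\label{weak}
|\{t\,|\,|S_n(f,t)|>\lambda\}|\leq C\|f\|_1/\lambda\qquad\text{for all}\,\,n\,\,\text{and}\,\,\lambda>0.
\end{equation}
Hence $S_n(f,\cdot)\to f$ in measure. So, if the function is given first, there is always a sequence $(n_j)$ with $S_{n_j}(f,t)\to f(t)$ almost everywhere.

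Thus divergence and universality on a set of positive measure can always be removed by thinning out the indices, and one wants to know how much thinning is needed. This is the following problem of Ul'yanov \cite{U}.
\begin{quote}
{\it Is there a sequence $\omega(j)$ such that every $f\in L^1(\mathbb T)$ has an almost everywhere convergent subsequence $S_{n_j}(f,\cdot)$ with $n_j\leq\omega(j)$ for all $j$?}
\end{quote}
It is discussed as an open problem in Konyagin's lecture \cite{Ko3}, and we know of no later solution. For the Walsh system, and for functions in the Hardy space $H^1$ (see \cite{Z}, Ch XV), the answer is affirmative and $n_j=2^j$ works.

We use two definitions. In what follows $\omega:\mathbb N\to\mathbb N$ is any function with $\omega(k)\geq k$.

\begin{definition}
A sequence $(n_j)$ is $\omega$-slow if it has a term in the interval $[k,\omega(k)]$ for every large $k$.
\end{definition}

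If $n_j\leq\omega(j)$ for all large $j$, then $(n_j)$ is $\omega$-slow, because $k\leq n_k\leq\omega(k)$ for large $k$.

\begin{definition}
A function $f\in L^1(\mathbb T)$ is universal at $t$ along $(n_j)$ if the set $\{S_{n_j}(f,t)\,|\,j\in\mathbb N\}$ is dense in $\mathbb C$.
\end{definition}

For $n_j=j$ this is universality on the set $\{t\}$ in the sense of \cite{PP}.

Our main result, Theorem 4.1, says that {\it for every $\omega$, quasi all $f\in L^1(\mathbb T)$ are universal at almost every point along every $\omega$-slow sequence}. So Ul'yanov's problem has a negative answer. A single function diverges almost everywhere along all sequences of a prescribed growth, including those chosen with full knowledge of the function.

The proof sets two mechanisms of divergence against each other. The first is the one of Kolmogorov and Gosselin: point masses in an arithmetic progression of step $\alpha$ are smoothed out at successive frequencies. It works for indices $n$ with $n\alpha$ close to $2\pi\mathbb Z$, and a sequence which knows $\alpha$ can avoid these. The second is a Dirichlet kernel sum whose terms have independent phases, as in Stein's version \cite{S} of Kolmogorov's example. A sequence which knows the positions of the masses can defeat it by keeping the phases fixed. The new step is to encode the steps $\alpha$ of many progressions of the first kind in the positions of one family of the second kind. Then every escape from the first mechanism produces fresh phases in the second.

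Section 2 contains three auxiliary estimates and section 3 the construction just described. In section 4 we prove the main theorem. In section 5 we check that its hypotheses cannot be relaxed in three natural ways, and we list some open problems.

The letter $C$ and the symbol $O(\cdot)$ always stand for absolute constants, and $[x]$ is the integer part of $x$.

\section{Sums of Dirichlet kernels over a grid.}

Let
$$D_n(t)=\sum_{k=-n}^ne^{ikt}=\sin nt\,\cot\frac t2+\cos nt$$
be the Dirichlet kernel and let $V_d$ be the de la Vall\'ee Poussin kernel. The latter is a real trigonometric polynomial with $\|V_d\|_1\leq 3$, $0\leq\widehat{V_d}\leq 1$ and
\begin{equation}\label{vp}
S_n(V_d,\cdot)=D_n\quad\text{if}\,\,n\leq d,\qquad S_n(V_d,\cdot)=V_d\quad\text{if}\,\,n\geq 2d.
\end{equation}
For real weights $a_{\nu}$ and points $y_{\nu}\neq t$ we have
\begin{equation}\label{amp}
\sum_{\nu}a_{\nu}D_n(t-y_{\nu})=\im\big(e^{int}U(t)\big)+O\Big(\sum_{\nu}|a_{\nu}|\Big),
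\end{equation}
where
$$U(t)=\sum_{\nu}a_{\nu}e^{-iny_{\nu}}\cot\frac{t-y_{\nu}}2.$$
We call $U$ the amplitude of the sum. If $t$ is at distance at least $\rho$ from all the $y_{\nu}$, then
\begin{equation}\label{der}
|U'(t)|\leq C\rho^{-2}\sum_{\nu}|a_{\nu}|.
\end{equation}

Let $(\sigma_m)_{m\geq 0}$ be the Rudin--Shapiro sequence of signs \cite{R}. On a dyadic interval of $2^r$ integers it coincides, up to sign, with the coefficients of one of the two Rudin--Shapiro polynomials of that length, and these polynomials are bounded by $2^{(r+1)/2}$ on $\mathbb T$. Every interval $I$ of nonnegative integers is a disjoint union of dyadic intervals, at most two of each length. Summing by parts we get, for real $\theta$ and real $w_m$ monotone on $I$,
\begin{equation}\label{rs}
\Big|\sum_{m\in I}\sigma_mw_me^{im\theta}\Big|\leq C(\#I)^{1/2}\max_{m\in I}|w_m|.
\end{equation}

Now let $M\geq 2$ and let $B$ be a multiple of $4$. The {\it grid with $M$ blocks of $B$ points} has step $\alpha=2\pi/(MB)$ and consists of the points
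$$y_{m,b}=(mB+b)\alpha,\qquad 0\leq m<M,\quad 0\leq b<B.$$
Its {\it test intervals} are
$$J_{m,k}=\big[y_{m,k}+\tfrac{\alpha}4,\,y_{m,k}+\tfrac{3\alpha}4\big],\qquad 0\leq m<M,\quad\tfrac B4\leq k<\tfrac{3B}4.$$
They are disjoint, they lie at distance at least $\alpha/4$ from the grid, and they fill one quarter of each block arc $[mB\alpha,(m+1)B\alpha)$. For these values of $k$,
\begin{equation}\label{harm}
\sum_{b=0}^{B-1}\frac 1{|k+\frac 12-b|}=2\log B+O(1),\qquad\sum_{b=k+1}^{B-1}\frac 1{|k+\frac 12-b|}=\log B+O(1).
\end{equation}

If each block carries its Rudin--Shapiro sign, then on a test interval only one block matters, whatever the frequency is.

\begin{proposition}
Let $R$ be a positive integer with $M\leq R^2$. Let $z_{m,b}$ be complex numbers with $|z_{m,b}|\leq 1$ which depend only on $b$ and $[m/R]$. Then for every integer $n$ and every $t\in J_{m,k}$,
$$\frac{\alpha}2\sum_{m',b}\sigma_{m'}z_{m',b}\,e^{-iny_{m',b}}\cot\frac{t-y_{m',b}}2=\sigma_me^{-inmB\alpha}\sum_{b=0}^{B-1}\frac{z_{m,b}\,e^{-inb\alpha}}{k+\frac 12-b}+O(1).$$
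\end{proposition}

\begin{proof}
Write $t=(mB+u)\alpha$, so that $|u-k-\frac 12|\leq\frac 14$ and $|u-b|\leq\frac{3B}4$ for all $b$. For $m'=m$ we have
$$\frac{\alpha}2\cot\frac{t-y_{m,b}}2=\frac 1{u-b}+O(\alpha)=\frac 1{k+\frac 12-b}+O\Big(\alpha+\frac 1{(k+\frac 12-b)^2}\Big),$$
and the errors add up to $O(1)$.

It remains to show that, for each fixed $b$, the terms with $m'\neq m$ contribute $O(1/B)$. Let $w_{m'}=\frac{\alpha}2\cot\frac{t-y_{m',b}}2$ and let $\Delta(m')$ be the distance from $m'$ to $m$ modulo $M$. The distance from $t$ to $y_{m',b}$ on $\mathbb T$ is at least $\Delta(m')B\alpha/4$, so $|w_{m'}|\leq 4/(B\Delta(m'))$. Also $w_{m'}$ is monotone for $0\leq m'<m$ and for $m<m'<M$.

The indices with $2^r\leq\Delta(m')<2^{r+1}$ can be divided into at most $C(1+2^r/R)$ intervals, each with at most $C\min(2^r,R)$ elements, on which $z_{m',b}$ is constant and $w_{m'}$ is monotone. By \eqref{rs}, with $\theta=-nB\alpha$, these indices contribute at most
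$$C\Big(1+\frac{2^r}R\Big)\frac{\min(2^r,R)^{1/2}}{B2^r}\leq\frac CB\big(2^{-r/2}+R^{-1/2}\big).$$
There are at most $1+2\log_2R$ values of $r$, so the total is $O(1/B)$.
\end{proof}

The next estimate passes from the size of the amplitude to the values of the sum.

\begin{proposition}
Let $0<\delta<1$ and let $J$ be an interval of length at least $2\pi/n$. Let $U:J\to\mathbb C$ be continuous, with $2\leq|U|\leq 30$ and $|U(t)-U(t')|\leq\delta/4$ whenever $|t-t'|\leq 2\pi/n$. Then
$$\big|\{t\in J\,|\,|\im(e^{int}U(t))-1|<\delta/2\}\big|\geq\frac{\delta}{800}\,|J|.$$
\end{proposition}

\begin{proof}
At least half of $J$ is covered by disjoint subintervals of length $2\pi/n$. On one of them replace $U$ by one of its values, $U_0$. The function $\im(e^{int}U_0)$ runs through a full period, takes the value $1$, and has derivative at most $30n$ in modulus. So it differs from $1$ by less than $\delta/4$ on a set of length at least $\delta/(60n)$. This is a fraction $\delta/(120\pi)$ of the subinterval, and $240\pi<800$.
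\end{proof}

The last estimate is a standard symmetrization argument. What matters is that the bound does not depend on $L$.

\begin{proposition}
Let $q_0,\ldots,q_{B-1}$ be independent and uniformly distributed in $\{1,\ldots,L\}$, and let $\dist(\theta,2\pi\mathbb Z)\geq 2\pi/L$. Then for all complex $w_0,\ldots,w_{B-1}$,
$$\mathbb P\Big(\Big|\sum_bw_be^{-iq_b\theta}\Big|\geq\frac 14\sum_b|w_b|\Big)\geq\frac 1{2\cdot 12^B}.$$
\end{proposition}

\begin{proof}
Let $\xi_b=e^{-iq_b\theta}$ and let $(\xi_b')$ be an independent copy of $(\xi_b)$. Since $|\mathbb E\xi_b|\leq 1/(L|\sin\frac{\theta}2|)\leq\frac 12$, we have $\mathbb E|\xi_b-\xi_b'|^2\geq\frac 32$. As $|\xi_b-\xi_b'|\leq 2$, it follows that $|\xi_b-\xi_b'|\geq 1$ with probability at least $\frac 16$. So this inequality holds for all $b$ with probability at least $6^{-B}$.

When it does, some choice of signs gives
$$\Big|\sum_b\pm w_b(\xi_b-\xi_b')\Big|\geq\frac 12\sum_b|w_b|,$$
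as one sees by aligning either the real or the imaginary parts. Interchanging $\xi_b$ and $\xi_b'$ for any set of indices $b$ preserves the joint distribution. Therefore $|\sum_bw_b\xi_b-\sum_bw_b\xi_b'|\geq\frac 12\sum_b|w_b|$ with probability at least $2^{-B}6^{-B}$. In that event one of the two sums, which have the same distribution, has modulus at least $\frac 14\sum_b|w_b|$.
\end{proof}

\section{One polynomial for all slow choices of indices.}

We need a finite version of Definition 1.1.

\begin{definition}
A set of integers $\Lambda\subseteq[N,N']$ is an $\omega$-net in $[N,N']$ if it meets every interval $[k,\omega(k)]$ which is contained in $[N,N']$.
\end{definition}

Fix $\omega$ and let $B$ be a large multiple of $4$. We put
$$\kappa=\frac 6{\log B},\qquad K=2\cdot 12^B,$$
and then choose a multiple $L$ of $4$ so large that
$$\kappa'=\frac{16}{\log L}\leq\frac{\kappa}K.$$
Let $P=L^{BK}$ and $N_0=M_0=P^2$. The {\it coarse grid} is the grid with $M_0$ blocks of $B$ points. We denote its step, points and test intervals by $\alpha_0$, $y^0_{m,b}$ and $J^0_{m,k}$.

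For $s=1,\ldots,K$ in turn we define the {\it $s$-th fine grid}. It has
$$M_s=(KBN_{s-1})^2$$
blocks of $L$ points, step $\alpha_s=2\pi/(M_sL)$, points $y^s_{m,b}$ and test intervals $J^s_{m,l}$. With it we associate the integers
$$d_{s,0}=[B\alpha_s^{-2}]+1,\qquad d_{s,l+1}=\omega(2d_{s,l})\quad(0\leq l<L),\qquad N_s=d_{s,L},$$
and the windows
$$W_{s,l}=[2d_{s,l},d_{s,l+1}],\qquad 0\leq l<L.$$
Note that $N_{s-1}<M_s<d_{s,0}$, and that every $\omega$-net in $[1,N_K]$ meets every window. Also,
\begin{equation}\label{later}
\sum_{s<r\leq K}L\alpha_r=\sum_{s<r\leq K}\frac{2\pi}{M_r}\leq\frac{2\pi}{(BN_s)^2},\qquad 0\leq s\leq K.
\end{equation}

Next we encode the steps $\alpha_1,\ldots,\alpha_K$ in the coarse grid. There are exactly $P$ matrices
$$q=(q_{b,s}),\qquad 0\leq b<B,\quad 1\leq s\leq K,$$
with entries in $\{1,\ldots,L\}$. We number them from $0$ to $P-1$ and give the coarse block $m$ the matrix $q$ with number $[m/P]$. Thus each matrix is used by $P$ consecutive blocks. The points of this block will be displaced by
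$$\tau_{m,b}=\sum_{s=1}^Kq_{b,s}\alpha_s.$$
By \eqref{later} with $s=0$ we have $0<\tau_{m,b}\leq\alpha_0^2$.

Finally we set $g=g_0+g_1+\cdots+g_K$, where
\begin{align*}
g_0(t)&=\frac{\kappa\alpha_0}2\sum_{m,b}\sigma_mV_{N_K}(t-y^0_{m,b}-\tau_{m,b}),\\
g_s(t)&=\frac{\kappa'\alpha_s}2\sum_{m,b}\sigma_mV_{d_{s,b}}(t-y^s_{m,b}),\qquad 1\leq s\leq K.
\end{align*}
The moduli of the weights add up to $\pi\kappa$ in $g_0$ and to $\pi\kappa'$ in each of the other $g_s$. Hence $g$ is a real trigonometric polynomial and
\begin{equation}\label{norm}
\|g_s\|_1\leq 3\pi\kappa'\quad(1\leq s\leq K),\qquad\|g\|_1\leq 6\pi\kappa.
\end{equation}
Similarly, the function
$$\Gamma(t)=\sum_{s=1}^K\frac{\kappa'\alpha_s}2\sum_{m,b}|V_{d_{s,b}}(t-y^s_{m,b})|$$
satisfies $\|\Gamma\|_1\leq 3\pi\kappa$.

We now compute the partial sums of $g$ at an index $n\in W_{s,l}$. Consider the amplitudes
\begin{align*}
U_n(t)&=\frac{\kappa\alpha_0}2\sum_{m,b}\sigma_me^{-in(y^0_{m,b}+\tau_{m,b})}\cot\frac{t-y^0_{m,b}-\tau_{m,b}}2,\\
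U_n^{s,l}(t)&=\frac{\kappa'\alpha_s}2\sum_m\sum_{b>l}\sigma_me^{-iny^s_{m,b}}\cot\frac{t-y^s_{m,b}}2.
\end{align*}
By \eqref{vp}, the operator $S_n$ turns every kernel of $g_0$ into a Dirichlet kernel. It leaves $g_1,\ldots,g_{s-1}$ unchanged, and the sum of these is bounded by $\Gamma$. For $r>s$, estimate \eqref{rs} applied to the sum over $m$ shows that all Fourier coefficients of $g_r$ are $O(\kappa'M_r^{-1/2})$. Since $n\leq N_s\leq M_r^{1/2}$, we get $S_n(g_r,t)=O(\kappa')$. Therefore, by \eqref{amp},
\begin{equation}\label{A}
S_n(g,t)=\im\big(e^{int}U_n(t)\big)+S_n(g_s,t)+O(\kappa+\Gamma(t)).
\end{equation}
In $g_s$ the kernels with $b\leq l$ are unchanged and those with $b>l$ become Dirichlet kernels. So we also have
\begin{equation}\label{B}
S_n(g,t)=\im\Big(e^{int}\big(U_n(t)+U_n^{s,l}(t)\big)\Big)+O(\kappa+\Gamma(t)).
\end{equation}

Let $t\in J^0_{m,k}$. Since $0<\tau_{m',b}\leq\alpha_0^2$ and $t$ is at distance at least $\alpha_0/4$ from the coarse grid, deleting the displacements inside the cotangents changes each cotangent by $O(1)$, and hence $U_n(t)$ by $O(\kappa)$. Proposition 2.1, with $R=P$ and $z_{m,b}=e^{-in\tau_{m,b}}$, then gives
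\begin{equation}\label{coarse}
|U_n(t)|=\kappa\,\Big|\sum_{b=0}^{B-1}\frac{e^{-in(b\alpha_0+\tau_{m,b})}}{k+\frac 12-b}\Big|+O(\kappa).
\end{equation}
In particular, by \eqref{harm},
\begin{equation}\label{upper}
|U_n(t)|\leq 12+O(\kappa)\qquad\text{on all coarse test intervals.}
\end{equation}
For $t\in J^s_{m,l}$ we use Proposition 2.1 with $R=M_s$ and with $z_{m,b}$ equal to $1$ for $b>l$ and to $0$ otherwise. It gives
\begin{equation}\label{fine}
|U_n^{s,l}(t)|=\kappa'\,\Big|\sum_{b=l+1}^{L-1}\frac{e^{-inb\alpha_s}}{l+\frac 12-b}\Big|+O(\kappa').
\end{equation}
Lastly, $n\geq B\alpha_s^{-2}\geq B\alpha_0^{-2}$. So \eqref{der} shows that, over a distance $2\pi/n$, the amplitude $U_n$ varies by $O(1/B)$ within a coarse test interval, and $U_n^{s,l}$ varies by $O(1/B)$ within a test interval of the $s$-th fine grid. All these intervals are longer than $2\pi/n$.

\begin{theorem}
Let $\omega$ be given and let $0<\delta<1$, $\epsilon>0$. There are a real trigonometric polynomial $g$ with $\|g\|_1<\epsilon$ and an integer $N'$ such that, for every $\omega$-net $\Lambda$ in $[1,N']$,
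$$\big|\{t\,|\,|S_n(g,t)-1|<\delta\,\,\text{for some}\,\,n\in\Lambda\}\big|\geq 10^{-5}\delta.$$
\end{theorem}

\begin{proof}
We take the polynomial $g$ constructed above and $N'=N_K$. The number $B$ is taken large, depending only on $\delta$ and $\epsilon$. Since $\kappa\to 0$ as $B\to+\infty$, \eqref{norm} gives $\|g\|_1<\epsilon$.

Let $\Lambda$ be an $\omega$-net in $[1,N']$ and choose $n_{s,l}\in\Lambda\cap W_{s,l}$ for all $s,l$. We claim that there are disjoint intervals $J$, of total measure at least $\frac 1{32}$, and for each of them an index $n\in\Lambda$ and a function $U$ satisfying the hypotheses of Proposition 2.2, such that
\begin{equation}\label{claim}
\big|S_n(g,t)-\im\big(e^{int}U(t)\big)\big|\leq C(\kappa+\Gamma(t))+\Theta(t),\qquad t\in J.
\end{equation}
Here $\Theta\geq 0$ is one function for all the intervals, with $|\{\Theta>\lambda\}|\leq C\kappa/\lambda$ for all $\lambda>0$.

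\smallskip
{\it Case 1. There is an $s$ such that $\dist(n_{s,l}\alpha_s,2\pi\mathbb Z)<2\pi/L$ for all $l$.}

We use those test intervals $J^s_{m,l}$ whose block arc is contained in a coarse test interval. The coarse test intervals have length $\alpha_0/2$ and total measure $\frac 14$, while the block arcs of the $s$-th grid have length $L\alpha_s\leq\alpha_0^2$. So the block arcs in question have total measure at least $\frac 18$, and their test intervals have total measure at least $\frac 1{32}$.

On $J^s_{m,l}$ we take $n=n_{s,l}$ and $U=U_n+U_n^{s,l}$. Let $\theta\equiv n\alpha_s\pmod{2\pi}$ with $|\theta|<2\pi/L$. Replacing $e^{-ib\theta}$ by $e^{-i(l+1/2)\theta}$ changes each term of the sum in \eqref{fine} by at most $|\theta|$, and so the whole sum by $O(1)$. Hence \eqref{harm} gives
$$|U_n^{s,l}(t)|=\kappa'\log L+O(\kappa')=16+O(\kappa).$$
Together with \eqref{upper} this shows that $2\leq|U|\leq 30$ for large $B$. The condition on the variation of $U$ was checked before the theorem, and \eqref{B} is \eqref{claim} with $\Theta=0$.

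\smallskip
{\it Case 2. For every $s$, one of the indices $n_{s,l}$, which we call $n_s$, satisfies $\dist(n_s\alpha_s,2\pi\mathbb Z)\geq 2\pi/L$.}

Fix $k$ with $\frac B4\leq k<\frac{3B}4$ and let $H=\sum_{b=0}^{B-1}|k+\frac 12-b|^{-1}$. Choose the coarse block $m$ uniformly at random. Then the entries $q_{b,s}$ of its matrix are independent and uniformly distributed in $\{1,\ldots,L\}$. Put
$$X_s=\sum_{b=0}^{B-1}\frac 1{k+\frac 12-b}\exp\Big(-in_s\Big(b\alpha_0+\sum_{r\leq s}q_{b,r}\alpha_r\Big)\Big).$$
This random variable depends only on the first $s$ columns of the matrix. Once the first $s-1$ columns are fixed, it has the form $\sum_bw_be^{-iq_{b,s}n_s\alpha_s}$ with $\sum_b|w_b|=H$. By Proposition 2.3, the conditional probability that $|X_s|\geq H/4$ is at least $1/K$. Therefore
$$\mathbb P\big(|X_s|<H/4\,\,\text{for all}\,\,s=1,\ldots,K\big)\leq\Big(1-\frac 1K\Big)^K<\frac 12.$$
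So at least half of the coarse test intervals $J^0_{m,k}$ have an $s$ with $|X_s|\geq H/4$. These are our intervals, and their total measure is at least $\frac 18$. On each of them we take $n=n_s$ for such an $s$, and $U=U_n$.

By \eqref{later} and $n_s\leq N_s$, the columns $r>s$ change each phase in \eqref{coarse} by at most $2\pi/B^2$. Thus the sum in \eqref{coarse} equals $X_s+O(1)$, and
$$|U(t)|\geq\frac{\kappa H}4-O(\kappa)=3-O(\kappa).$$
With \eqref{upper} we get $2\leq|U|\leq 30$ for large $B$, and the condition on the variation holds as before. Now \eqref{A} is \eqref{claim} with $\Theta(t)=\max_s|S_{n_s}(g_s,t)|$. By \eqref{weak} and \eqref{norm},
$$|\{\Theta>\lambda\}|\leq CK\kappa'/\lambda\leq C\kappa/\lambda.$$

\smallskip
The claim is proved in both cases. By Proposition 2.2 we have $|\im(e^{int}U(t))-1|<\delta/2$ on a subset of the union of our intervals which has measure at least $\delta/25600$. For large $B$ the right side of \eqref{claim} is at most $\delta/2$ outside a set of measure $C\kappa/\delta$. It only remains to take $B$ so large that $\delta/25600-C\kappa/\delta\geq 10^{-5}\delta$.
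\end{proof}

The conclusion of Theorem 3.1 remains true if $N'$ is increased, since the part of a net which lies in a smaller interval is a net in that interval.

\section{Universality almost everywhere along all slow sequences.}

We pass from the value $1$ to arbitrary values, and from measure $10^{-5}\delta$ to full measure, by the usual device of dilation. Two elementary facts are needed.

First, let $h,g$ be trigonometric polynomials, $\|h\|_A=\sum_k|\widehat h(k)|$, and let $m\geq\deg h$ be a positive integer. For $G(t)=h(t)g(mt)$ and all $n$,
\begin{equation}\label{dil}
\big|S_n(G,t)-h(t)S_{[n/m]}(g,mt)\big|\leq 4\|h\|_A\|g\|_1.
\end{equation}
Indeed, $S_n$ keeps the whole of $\widehat g(k)h(t)e^{ikmt}$ when $|k|\leq[n/m]-1$ and none of it when $|k|\geq[n/m]+2$. At most four values of $k$ remain, and $|\widehat g(k)|\leq\|g\|_1$.

Second, for every measurable $F\subseteq\mathbb T$,
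\begin{equation}\label{mix}
|\{t\in F\,|\,mt\in E\}|\to|F|\,|E|\qquad\text{as}\,\,m\to+\infty,
\end{equation}
uniformly over all measurable $E\subseteq\mathbb T$. For an interval $F$ the error is at most $1/m$, and the general case follows by approximating $F$ with finite unions of intervals.

For $a\in\mathbb C$, $0<\delta<1$ and $N\in\mathbb N$, let $\mathcal O(a,\delta,N)$ be the set of all $f\in L^1(\mathbb T)$ for which there is an $N'\geq N$ such that every $\omega$-net $\Lambda$ in $[N,N']$ satisfies
\begin{equation}\label{O}
\big|\{t\,|\,|S_n(f,t)-a|<\delta\,\,\text{for some}\,\,n\in\Lambda\}\big|>1-\delta.
\end{equation}

\begin{proposition}
The set $\mathcal O(a,\delta,N)$ is open and dense in $L^1(\mathbb T)$.
\end{proposition}

\begin{proof}
For fixed $N'$ there are finitely many nets, and each $S_n$ is continuous from $L^1(\mathbb T)$ to $C(\mathbb T)$. Since the inequalities in \eqref{O} are strict, the set is open.

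To prove density, let $p$ be a trigonometric polynomial and let $\epsilon>0$ be small. Put
$$h=a-p,\qquad\delta'=\frac{\delta}{2(1+\|h\|_{\infty})},\qquad\gamma=10^{-5}\delta',$$
and fix $r$ with $(1-\gamma)^r<\delta/4$. Starting from $N_0=\max(N,\deg p)$, we choose integers $N_0<m_1\leq N_1<m_2\leq\ldots\leq N_r$ and polynomials $g_1,\ldots,g_r$. (These letters no longer refer to the objects of section 3.) For a set of integers $\Lambda$ we write
\begin{align*}
E_{\nu}(\Lambda)&=\{t\,|\,|S_{[n/m_{\nu}]}(g_{\nu},t)-1|<\delta'\,\,\text{for some}\,\,n\in\Lambda\cap[m_{\nu},N_{\nu}]\},\\
F_{\nu}(\Lambda)&=\{t\,|\,m_{\mu}t\notin E_{\mu}(\Lambda)\,\,\text{for}\,\,\mu=1,\ldots,\nu\},\qquad F_0(\Lambda)=\mathbb T.
\end{align*}

Suppose that the first $\nu-1$ steps are done. There are only finitely many different sets $F_{\nu-1}(\Lambda)$. By \eqref{mix} we can choose $m_{\nu}>N_{\nu-1}$ so that for each such set $F$ and every measurable $E$,
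\begin{equation}\label{ind}
|\{t\in F\,|\,m_{\nu}t\in E\}|\geq|F|\,|E|-\gamma\delta/4.
\end{equation}
Then we apply Theorem 3.1 to the function $\omega_{\nu}(k)=\omega(m_{\nu}k)$ and the numbers $\delta'$ and $\epsilon/r$. This gives $g_{\nu}$ and an integer $N_{\nu}$, which we increase so that it exceeds both $m_{\nu}$ and the degree of $h(t)g_{\nu}(m_{\nu}t)$.

Now put
$$f(t)=p(t)+h(t)\sum_{\nu=1}^rg_{\nu}(m_{\nu}t),\qquad N'=N_r.$$
Then $\|f-p\|_1\leq\epsilon\|h\|_{\infty}$. Let $\Lambda$ be an $\omega$-net in $[N,N']$.

If $\omega_{\nu}(k)\leq N_{\nu}$, then $\Lambda$ contains some $n\in[m_{\nu}k,\omega(m_{\nu}k)]$, and for this $n$ we have $[n/m_{\nu}]\in[k,\omega_{\nu}(k)]$. So the numbers $[n/m_{\nu}]$ with $n\in\Lambda\cap[m_{\nu},N_{\nu}]$ form an $\omega_{\nu}$-net in $[1,N_{\nu}]$. Hence $|E_{\nu}(\Lambda)|\geq\gamma$, and \eqref{ind} gives
$$|F_{\nu}(\Lambda)|\leq(1-\gamma)|F_{\nu-1}(\Lambda)|+\gamma\delta/4.$$
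Consequently $|F_r(\Lambda)|\leq(1-\gamma)^r+\delta/4<\delta/2$.

Let $t\notin F_r(\Lambda)$. Then there are $\nu$ and $n\in\Lambda\cap[m_{\nu},N_{\nu}]$ with $|S_{[n/m_{\nu}]}(g_{\nu},m_{\nu}t)-1|<\delta'$. The operator $S_n$ leaves $p$ and the terms of $f$ with index $\mu<\nu$ unchanged. To the terms with $\mu\geq\nu$ we apply \eqref{dil}, noting that $[n/m_{\mu}]=0$ for $\mu>\nu$. Since $p+h=a$, we obtain
$$|S_n(f,t)-a|\leq\delta'\|h\|_{\infty}+\|h\|_A\Big(\sum_{\mu=1}^r|g_{\mu}(m_{\mu}t)|+5\epsilon\Big).$$
The first term is less than $\delta/2$. The second has integral at most $6\epsilon\|h\|_A$, so for small $\epsilon$ it is less than $\delta/2$ outside a set of measure $\delta/2$. This proves \eqref{O}. Thus $\mathcal O(a,\delta,N)$ contains functions arbitrarily close to $p$.
\end{proof}

\begin{theorem}
For every $\omega$, quasi all $f\in L^1(\mathbb T)$ have the following property: if $(n_j)$ is any $\omega$-slow sequence, then $f$ is universal at $t$ along $(n_j)$ for almost every $t\in\mathbb T$.

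The same holds in the space of real integrable functions, with density in $\mathbb R$ in place of density in $\mathbb C$.
\end{theorem}

\begin{proof}
By Proposition 4.1 and Baire's theorem, the intersection of the sets $\mathcal O(a,1/k,N)$ over $a\in\mathbb Q+i\mathbb Q$, $k\geq 2$ and $N\in\mathbb N$ is a dense $G_{\delta}$ set. Let $f$ belong to it and let $(n_j)$ be $\omega$-slow. If $N$ is large, then for every $N'$ the terms of the sequence which lie in $[N,N']$ form an $\omega$-net in $[N,N']$. Therefore the set
$$G(a,k)=\{t\,|\,|S_{n_j}(f,t)-a|<1/k\,\,\text{for some}\,\,j\}$$
has measure greater than $1-1/k$. These sets decrease as $k$ increases, so all of them have measure $1$. At each point of their intersection the values $S_{n_j}(f,t)$ are dense in $\mathbb C$.

If $p$ and $a$ are real, then the function constructed in Proposition 4.1 is real. This gives the second statement.
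\end{proof}

In particular, we have the answer to Ul'yanov's question.

\begin{corollary}
For every sequence of positive numbers $\omega(j)$ there is a real $f\in L^1(\mathbb T)$ such that
$$\varlimsup_{j\to+\infty}S_{n_j}(f,t)=+\infty,\qquad\varliminf_{j\to+\infty}S_{n_j}(f,t)=-\infty\qquad\text{almost everywhere}$$
for every sequence $(n_j)$ with $n_j\leq\omega(j)$ for all large $j$.
\end{corollary}

\begin{proof}
Apply the real case of Theorem 4.1 to the function $j+[\omega(j)]$.
\end{proof}

\section{Convergence under weaker requirements.}

When $\omega(k)\geq 2k$, the exceptional null set in Theorem 4.1 must depend on the sequence, and ``almost every'' cannot be replaced by ``every''. Indeed, the theorem of Marcinkiewicz and Zygmund on strong summability (\cite{Z}, Ch XIII) says that for $f\in L^1(\mathbb T)$,
$$\frac 1N\sum_{n=1}^N|S_n(f,t)-f(t)|\to 0\qquad\text{almost everywhere.}$$
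At each such point $S_n(f,t)\to f(t)$ along a sequence of density one, and this sequence is $\omega$-slow.

The next two propositions show that Corollary 4.1 becomes false if we impose any stronger integrability condition, or if we require $n_j\leq\omega(j)$ only infinitely often. Positive results for such weakened forms of Ul'yanov's problem go back to Konyagin \cite{Ko1}, \cite{Ko3}. We include short proofs only to locate the limits of our theorem.

\begin{proposition}
Let $\Phi:[0,+\infty)\to[0,+\infty)$ be nondecreasing, with $\Phi(u)/u\to+\infty$ as $u\to+\infty$. There is an $\omega$ such that every $f$ with $\Phi(|f|)\in L^1(\mathbb T)$ satisfies $S_{n_j}(f,t)\to f(t)$ almost everywhere for some sequence with $n_j\leq\omega(j)$ for all $j$.
\end{proposition}

\begin{proof}
Choose integers $H_j\geq 1$ with $u\leq 4^{-j}\Phi(u)$ for $u\geq H_j$. Put $k_1=1$, $k_{j+1}=k_j+16^jH_j^2$ and $\omega(j)=2^{k_{j+1}}$.

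Let $f_j$ be equal to $f$ where $|f|\leq H_j$ and to $0$ elsewhere. Then $\|f_j\|_2\leq H_j$ and $\|f-f_j\|_1\leq 4^{-j}\|\Phi(|f|)\|_1$. By Parseval's identity there is an $n_j=2^k$, with $k_j\leq k<k_{j+1}$, such that
$$\sum_{n_j<|\nu|\leq 2n_j}|\widehat{f_j}(\nu)|^2\leq 16^{-j}.$$
Hence $\|S_{n_j}(f_j,\cdot)-V_{n_j}*f_j\|_2\leq 4^{-j}$. To $f-f_j$ we apply \eqref{weak} and $\|V_d\|_1\leq 3$. We find that $|S_{n_j}(f,\cdot)-V_{n_j}*f|\leq 2^{1-j}$ outside a set of measure $C2^{-j}(1+\|\Phi(|f|)\|_1)$. Since $V_d*f\to f$ almost everywhere by the Fej\'er--Lebesgue theorem, the Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{proposition}
Let $T_1=2$ and $T_{j+1}=2^{T_j}$. Every $f\in L^1(\mathbb T)$ satisfies $S_{n_j}(f,t)\to f(t)$ almost everywhere for some sequence with $n_j\leq T_j$ for infinitely many $j$.
\end{proposition}

\begin{proof}
Let $0<\gamma<\frac 12$. We shall find arbitrarily large $s$ and sets $\Lambda\subseteq(T_{s-1},T_s]$ of $s$ integers such that $\max_{n\in\Lambda}|S_n(f,\cdot)-f|\leq C\gamma$ outside a set of measure $C\gamma$. The union of such sets, for $\gamma=2^{-k}$ and increasing $s$, is the required sequence.

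Subtracting a trigonometric polynomial, we may assume that $\|f\|_1\leq\gamma^2$. Then $|f|\leq\gamma$ outside a set of measure $\gamma$, and it is enough to bound the partial sums. Take the Calder\'on--Zygmund decomposition $f=v+\sum_Ib_I$ at height $\gamma$. Here $\|v\|_2^2\leq 2\gamma^3$, the arcs $I$ are disjoint with $\sum_I|I|\leq\gamma$, each $b_I$ is supported in $I$ and has mean zero, and $\sum_I\|b_I\|_1\leq 2\gamma^2$. The Carleson--Hunt inequality $\|\sup_n|S_n(v,\cdot)|\|_2\leq C\|v\|_2$ (see \cite{H}) gives $\sup_n|S_n(v,\cdot)|\leq\gamma$ outside a set of measure $C\gamma$.

Put $T=T_{s-2}$ and write $\sum_Ib_I=b'+b''+b'''$ according as $|I|\geq 1/T$, $1/T_{s+1}\leq|I|<1/T$, or $|I|<1/T_{s+1}$. Because of the zero means, $|S_n(b''',t)|\leq CT_s^2/T_{s+1}\leq\gamma$ for $n\leq T_s$ and large $s$. Each arc contributes to $b''$ for at most three values of $s$, so $\|b''\|_1\leq\gamma^2/s$ for infinitely many $s$. For such $s$ and any $s$ indices $n$, \eqref{weak} gives $\max_n|S_n(b'',\cdot)|\leq\gamma$ outside a set of measure $C\gamma$.

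Finally, let $U_n$ be the conjugate function of $e^{-iny}b'(y)$, so that
$$|S_n(b',t)|\leq|U_n(t)|+|U_{-n}(t)|+\|b'\|_1.$$
Divide $\mathbb T$ into $T^3$ equal arcs $A$, and sort the integers $n\in(T_{s-1},T_s]$ into classes by the values of the numbers $\int_Ae^{\pm iny}b'(y)\,dy$, taken with precision $T^{-5}$. There are at most $(CT^{10})^{2T^3}$ classes and $T_s=2^{2^T}$. So for large $s$ some class contains a set $\Lambda$ of $s$ elements.

If $t$ lies outside the tripled arcs $3I$, then on each $A$ which meets the support of $b'$ the kernel $\cot\frac{t-y}2$ is $O(T)$ and varies by $O(1/T)$. Hence $U_{\pm n}(t)-U_{\pm n'}(t)=O(1/T)$ for $n,n'\in\Lambda$. For one fixed $n'\in\Lambda$, the weak type inequality for the conjugate function gives $|U_{\pm n'}|\leq\gamma$ outside a set of measure $C\gamma$. Thus $\max_{n\in\Lambda}|S_n(b',\cdot)|\leq C\gamma$ outside a set of measure $C\gamma$ when $s$ is large.
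\end{proof}

The following questions remain open.

I. {\it Can the tower $T_j$ in Proposition 5.2 be replaced by an iterated exponential of fixed height?}

II. {\it For a given $\omega$, for instance $\omega(j)=2^j$, which functions $\Phi$ satisfy the conclusion of Proposition 5.1?}

III. {\it For which uniformly bounded complete orthonormal systems does Ul'yanov's problem have an affirmative answer?} The Walsh system is one of them, and by Corollary 4.1 the trigonometric system is not.

\begin{thebibliography}{99}

\bibitem{Ga}
M. R. Gabdullin, {\it Further results on everywhere divergent Fourier series}. arXiv:2612.06220.

\bibitem{Go}
R. P. Gosselin, {\it On the divergence of Fourier series}. Proc. Amer. Math. Soc. {\bf 9} (1958), 278--282.

\bibitem{HK}
G. Herzog and P. C. Kunstmann, {\it Universally divergent Fourier series via Landau's extremal functions}. Comment. Math. Univ. Carolinae {\bf 56} (2015), 159--168.

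\bibitem{H}
R. A. Hunt, {\it On the convergence of Fourier series}. Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968, 235--255.

\bibitem{K1}
A. Kolmogoroff, {\it Une s\'erie de Fourier--Lebesgue divergente presque partout}. Fund. Math. {\bf 4} (1923), 324--328.

\bibitem{K2}
A. Kolmogoroff, {\it Sur les fonctions harmoniques conjugu\'ees et les s\'eries de Fourier}. Fund. Math. {\bf 7} (1925), 24--29.

\bibitem{Ko1}
S. V. Konyagin, {\it Convergent subsequences of partial sums of Fourier series of $\varphi(L)$}. Orlicz Centenary Volume, Banach Center Publ. {\bf 64} (2004), 117--126.

\bibitem{Ko2}
S. V. Konyagin, {\it Divergence everywhere of subsequences of partial sums of trigonometric Fourier series}. Proc. Steklov Inst. Math. (2005), suppl. 2, S167--S175.

\bibitem{Ko3}
S. V. Konyagin, {\it Almost everywhere convergence and divergence of Fourier series}. Proceedings of the International Congress of Mathematicians, Madrid, 2006, Vol. II, 1393--1403.

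\bibitem{M}
J. M\"uller, {\it Continuous functions with universally divergent Fourier series on small subsets of the circle}. C. R. Acad. Sci. Paris, Ser. I {\bf 348} (2010), 1155--1158.

\bibitem{PP}
C. Papachristodoulos and M. Papadimitrakis, {\it On universality and convergence of the Fourier series of functions in the disc algebra}. arXiv:1503.03426.

\bibitem{R}
W. Rudin, {\it Some theorems on Fourier coefficients}. Proc. Amer. Math. Soc. {\bf 10} (1959), 855--859.

\bibitem{S}
E. M. Stein, {\it On limits of sequences of operators}. Ann. of Math. {\bf 74} (1961), 140--170.

\bibitem{T}
V. Totik, {\it On the divergence of Fourier series}. Publ. Math. Debrecen {\bf 29} (1982), 251--264.

\bibitem{U}
P. L. Ul'yanov, {\it Solved and unsolved problems in the theory of trigonometric and orthogonal series}. Russian Math. Surveys {\bf 19}, no 1 (1964), 1--62.

\bibitem{Z}
A. Zygmund, {\it Trigonometric Series, Vols. I, II}. Cambridge Univ. Press, Cambridge, 3rd edition, 2002.

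\end{thebibliography}
\end{document}
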